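\documentclass[11pt]{amsart}

\usepackage{geometry, amsmath, amssymb}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lm}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem*{uniq}{Uniqueness of the ground state}
\newtheorem*{nondeg}{Nondegeneracy of the ground state}

\theoremstyle{definition}
\newtheorem{oss}[teo]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}

\title{Uniqueness of ground states for the fractional $p-$Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation
\[
(-\Delta_p)^s u+\omega\,u^{p-1}=u^{q-1},
\]
either in a ball, with $\omega\ge 0$ and zero exterior data, or in $\R^N$, with $\omega>0$. We prove that its ground state is unique up to symmetries and nondegenerate, for every $1<p\le 2$, every $0<s<1$, every dimension and every subcritical exponent $q>p$. This extends the theorem of Frank, Lenzmann and Silvestre, as well as its counterpart in the ball, to a nonlinear operator. In particular, the first $q-$eigenvalue of a ball is simple, and the fractional Gagliardo-Nirenberg inequality has a single family of extremals. The main tool is an oscillation theorem for the second radial eigenvalue of the linearized operator. It comes from an inequality between the values of the kernel at four points and needs no extension problem.
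\end{abstract}

\maketitle
\begin{center}
\begin{minipage}{11cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

\subsection{Overview and aim}
Let $N\ge1$, $0<s<1$ and $1<p<\infty$. The fractional $p-$Laplacian $(-\Delta_p)^s$ is the differential of $\Phi_{s,p}/p$, where
\[
\Phi_{s,p}(u)=\int_{\R^N}\int_{\R^N}\frac{|u(x)-u(y)|^p}{|x-y|^{N+sp}}\,dx\,dy .
\]
Set $p^*=Np/(N-sp)$ if $sp<N$ and $p^*=\infty$ otherwise. Given an open set $\Omega$, a number $\omega\ge0$ and an exponent $q<p^*$, we call {\it ground state} any solution of
\begin{equation}
\label{min}
\lambda_{1,q}(\Omega)=\min\Big\{\Phi_{s,p}(u)+\omega\,\|u\|_{p}^p\ :\ u\in \widetilde W^{s,p}_0(\Omega),\ \|u\|_{q}=1\Big\}.
\end{equation}
Here $\widetilde W^{s,p}_0(\Omega)$ is the closure of $C_0^\infty(\Omega)$ in $W^{s,p}(\R^N)$. For $q>p$, ground states are multiples of the least energy solutions of
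\begin{equation}
\label{pde}
(-\Delta_p)^s u+\omega\,|u|^{p-2}u=|u|^{q-2}u\ \ \mbox{ in }\Omega,\qquad u=0\ \ \mbox{ in }\R^N\setminus\Omega .
\end{equation}

For $q=p$ and $\Omega$ bounded, \eqref{min} is the eigenvalue problem studied by Lindgren and Lindqvist \cite{LL}, Franzina and Palatucci \cite{FP} and Brasco and Parini \cite{BP}. Its basic property is the simplicity of the first eigenvalue, on which the construction of the second eigenvalue in \cite{BP} rests. Simplicity is a consequence of the {\it hidden convexity} of $\Phi_{s,p}$ as a function of $u^q$, see \cite{BF}. This convexity is lost as soon as $q>p$. One is then led to the following question:
\begin{center}
``{\it Is the ground state still unique for $q>p$, if $\Omega$ is a ball or the whole space?}''
\end{center}

For local operators the question reduces to an ordinary differential equation. We refer to Gidas, Ni and Nirenberg \cite{GNN} and Kwong \cite{Kw} for the Laplacian, and to Adimurthi and Yadava \cite{AY} and Serrin and Tang \cite{ST} for the $p-$Laplacian.

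In the nonlocal case no such reduction is possible. For $p=2$ and $\Omega=\R^N$, after the work of Amick and Toland \cite{AT} on the Benjamin-Ono equation, a positive answer was given by Frank and Lenzmann \cite{FL} for $N=1$ and by Frank, Lenzmann and Silvestre \cite{FLS} for every $N$. The ball was settled later, see Dieb, Ianni and Salda\~na \cite{DIS} and Fall and Weth \cite{FW}. Very recently Jiang, Zeng and Zhou \cite{JZZ} treated all positive solutions on the line, for a class of nonlinearities. All these results concern the {\it linear} operator $(-\Delta)^s$. The central step in \cite{FL,FLS,FW} is a count of the sign changes of a second eigenfunction, obtained from the Caffarelli-Silvestre extension \cite{CS} and planar topology (see \cite{KM} for other functions of the Laplacian). No such extension is available for $p\ne2$, and we know of no published answer to the question in that case.

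The aim of this paper is to give the answer in the whole singular range $1<p<2$.

\subsection{Main results}
From now on we assume that
\begin{equation}
\label{standing}
1<p\le2,\qquad \Omega=B_R \mbox{ with } 0<R\le\infty,\qquad \omega\ge0,\qquad \omega>0\ \mbox{ if } R=\infty,
\end{equation}
where $B_R$ is centered at the origin and $B_\infty=\R^N$. There is no restriction on $0<s<1$ or on $N\ge1$. The first result is the following (see Theorem \ref{teo:unique} for a stronger statement).

\begin{uniq}
Assume \eqref{standing} and let $p<q<p^*$. Then \eqref{min} has exactly one positive radial solution $U$. Moreover:
\begin{itemize}
\item if $\Omega$ is a ball, the only ground states are $U$ and $-U$;
\vskip.1cm
\item if $\Omega=\R^N$, the only ground states are $\pm\,U(\cdot-x_0)$, with $x_0\in\R^N$.
\end{itemize}
\end{uniq}

With $\omega=0$, this says that the sharp Poincar\'e-Sobolev inequality in a ball has a single line of extremals. With $\Omega=\R^N$, by optimizing \eqref{min} over dilations we get that equality in the sharp Gagliardo-Nirenberg inequality
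\[
\|u\|_q\le C\,\Phi_{s,p}(u)^{\frac\vartheta p}\,\|u\|_p^{1-\vartheta},\qquad \vartheta=\frac Ns\left(\frac1p-\frac1q\right),
\]
holds only for $u(x)=a\,U(b\,(x-x_0))$, with $a\in\R$, $b>0$ and $x_0\in\R^N$.

The second result concerns the linearized equation
\begin{equation}
\label{linintro}
2\int_{\R^N}\frac{|U(x)-U(y)|^{p-2}\,(\phi(x)-\phi(y))}{|x-y|^{N+sp}}\,dy+\omega\,U^{p-2}\phi=\frac{q-1}{p-1}\,\lambda_{1,q}(\Omega)\,U^{q-2}\phi\quad\mbox{ in }\Omega,
\end{equation}
with $\phi=0$ outside $\Omega$. It is understood weakly, in the space of all functions with finite linearized energy.

\begin{nondeg}
Under the same assumptions, if $\Omega$ is a ball then \eqref{linintro} has only the trivial solution. If $\Omega=\R^N$, its solutions are exactly the linear combinations of $\partial_1U,\dots,\partial_NU$.
\end{nondeg}

We make no claim for $p>2$. As in \cite{FLS}, we also make no claim on positive solutions of \eqref{pde} with Morse index larger than one.

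\subsection{Some words about the proof}
The general scheme is that of \cite{FL,FLS}: an oscillation estimate gives nondegeneracy, and nondegeneracy gives uniqueness by continuation. We perform the continuation in $q$, down to the eigenvalue problem. This idea goes back to Lin \cite{Lin} and is used for $(-\Delta)^s$ in \cite{DIS,FW}. Each step needs a different argument here, since the kernel in \eqref{linintro} depends on the unknown function $U$ and is infinite where $U(x)=U(y)$.

On radial functions, and with respect to the measure $U^{p-2}dx$, this kernel is
\[
A(r,t)=\left|\frac1{U(r)}-\frac1{U(t)}\right|^{p-2}\kappa(r,t),
\]
where $\kappa$ is the spherical mean of $|x-y|^{-N-sp}$. When $p\le 2$, {\it whatever the decreasing function $U$ is}, $A$ decreases away from the diagonal and satisfies
\[
A(r_1,r_3)\,A(r_2,r_4)\le A(r_1,r_4)\,A(r_2,r_3),\qquad r_1<r_2<r_3<r_4 .
\]
We show that these two properties can replace the extension: for a matrix which has them, and a monotone potential, the second eigenvector changes sign once (Theorem \ref{teo:matrix}). The first property is a form of stochastic monotonicity \cite{Da}. Inequalities like the second one appear in the work of Kalmanson \cite{Ka} and, as positivity of circular minors, for planar electrical networks \cite{CIM}. They differ from the total positivity of an integral kernel used in classical oscillation theory, which has recently been applied to Hardy-Littlewood-Sobolev extremals in \cite{Lu}.

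In the ball, the argument for $p=2$ also uses a Pohozaev identity with its boundary term. We replace it by a one-sided inequality which requires no boundary regularity. Finally, the energy is not twice differentiable for $p<2$, so we replace the Implicit Function Theorem by local minimization. Our treatment of the singular second order expansion is inspired by Figalli and Zhang \cite{FZ}.

\subsection{Plan of the paper}
Section \ref{sec:2} introduces the linearized problem. Section \ref{sec:3} contains the oscillation theorem. Nondegeneracy is proved in Section \ref{sec:4} and uniqueness in Section \ref{sec:5}. Two elementary computations are postponed to Appendix \ref{sec:A}.

\section{Definitions and preliminary results}
\label{sec:2}

\subsection{Notation}
We set $\sigma=sp$, $J_p(t)=|t|^{p-2}t$ and $u_\pm=\max\{\pm u,0\}$. We write $a\asymp b$ if $a/b$ lies between two positive constants, and we agree that $\infty\cdot0=0$. A radial function is also seen as a function of $r=|x|$. It is {\it symmetric decreasing} if it is nonnegative and nonincreasing in $r$.

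In order to treat the two terms of \eqref{min} at once, we work on the disjoint union of $\R^N\times\R^N$ and $\R^N$. On the first set we put
\[
Du(x,y)=u(x)-u(y),\qquad d\mu=|x-y|^{-N-\sigma}\,dx\,dy,
\]
and on the second one $Du(x)=u(x)$ and $d\mu=\omega\,dx$. The functional in \eqref{min} is then
\[
\F(u)=\int|Du|^p\,d\mu .
\]
If $u,v$ vanish outside $\Omega$ and $\Psi\ge0$ satisfies $\Psi(0,0)=0$, we have
\begin{equation}
\label{split}
\int\Psi(|Du|,|Dv|)\,d\mu=\int_{\Omega\times\Omega}\Psi(|Du|,|Dv|)\,d\mu+\int_\Omega V\,\Psi(|u|,|v|)\,dx,
\end{equation}
where
\[
V(x)=\omega+2\int_{\R^N\setminus\Omega}|x-y|^{-N-\sigma}\,dy .
\]
We denote by $\kappa(r,t)$ the mean value of $|x-y|^{-N-\sigma}$ over $|x|=r$, $|y|=t$. By Lemma \ref{lm:kappa}, on $\{r<t\}$ it is strictly increasing in $r$ and strictly decreasing in $t$. Thus $V$ is radial and nondecreasing, and $V\ge V(0)>0$ by \eqref{standing}.

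The space $X=\widetilde W^{s,p}_0(\Omega)$ consists of the functions in $W^{s,p}(\R^N)$ which vanish outside $\Omega$, and $\F^{1/p}$ is an equivalent, uniformly convex norm on it. It embeds in $L^\ell$ for $p\le\ell<p^*$, compactly if $R<\infty$. If $R=\infty$, a bounded sequence of symmetric decreasing functions is still precompact in $L^\ell$ for $p<\ell<p^*$, because it is dominated by $C\,|x|^{-N/p}$.

\subsection{Profiles}
Let $p\le q<p^*$, where $q=p$ is allowed only if $R<\infty$. A {\it $q-$profile} of $\Omega$ is a symmetric decreasing function $U\in X$ such that $\|U\|_q=1$ and
\begin{equation}
\label{eq}
\int J_p(DU)\,D\eta\,d\mu=\Lambda\int_\Omega U^{q-1}\eta\,dx\qquad\mbox{ for every }\eta\in X,
\end{equation}
where necessarily $\Lambda=\F(U)$.

\begin{lm}
\label{lm:profile}
A profile $U$ is bounded and continuous on $\R^N$. It is positive and strictly decreasing on $[0,R)$, and $U(r)\to0$ as $r\to R$.
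\end{lm}
\begin{proof}
Fix $\ell\in(q,p^*)$ and $k\ge1$. Set $k_j=k\,(2-2^{-j})$ and $Y_j=\int(U-k_j)_+^\ell\,dx$. On $\{U>k_{j+1}\}$ we have $1\le U\le2^{j+2}(U-k_j)$. Testing \eqref{eq} with $(U-k_{j+1})_+$ and using the embedding in $L^\ell$, we get $Y_{j+1}\le C^{j+1}Y_j^{\ell/p}$, with $C$ independent of $k$. If $k$ is large then $Y_0$ is small, so that $Y_j\to0$ and $U\le2k$.

Suppose that $U$ has a jump of size $b>0$ at a finite radius $r_0\in(0,R]$. Since $\F(U)<\infty$, this forces $\sigma<1$. We can then test \eqref{eq} with the characteristic function of $S=\{r_0-\eps<|x|<r_0\}$, which gives
\[
\int_S\int_{\R^N\setminus S}\frac{J_p(U(x)-U(y))}{|x-y|^{N+\sigma}}\,dy\,dx=O(\eps).
\]
We split the inner integral at $|y|=r_0$ and $|y|=r_0-\tau$, with $\tau>2\eps$, and obtain
\[
c\,b^{p-1}\eps^{1-\sigma}\le C\,\big(U(r_0-\tau)-U(r_0^-)\big)^{p-1}\eps^{1-\sigma}+C_\tau\,\eps .
\]
Dividing by $\eps^{1-\sigma}$ and sending first $\eps$ and then $\tau$ to $0$, we get a contradiction.

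Finally, suppose that $U$ equals a constant $b$ on an open annulus contained in $\Omega$. By \eqref{eq}, the function $r\mapsto\int J_p(b-U(y))\,\kappa(r,|y|)\,dy$ is constant there. But $U\not\equiv b$, so this function is strictly increasing by the monotonicity of $\kappa$. Hence $U$ is strictly decreasing, and the remaining assertions follow.
\end{proof}

\subsection{The linearized energy}
Given a profile $U$, we define
\[
\E(\phi,\eta)=\int|DU|^{p-2}D\phi\,D\eta\,d\mu,\qquad \langle\phi,\eta\rangle=\Lambda\int_\Omega U^{q-2}\phi\,\eta\,dx,
\]
and
\[
Q(\phi,\eta)=\E(\phi,\eta)-\gamma\,\langle\phi,\eta\rangle,\qquad\mbox{ where }\ \gamma=\frac{q-1}{p-1}.
\]
We write $\E(\phi)=\E(\phi,\phi)$, and similarly for other bilinear forms. Let $\cH$ be the set of measurable functions $\phi$ which vanish outside $\Omega$ and satisfy $\E(\phi)<\infty$. By \eqref{split} it is a Hilbert space, continuously embedded in $L^2(M)$, where
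\[
dM=U^{p-2}\,dx\quad\mbox{ on }\Omega.
\]
H\"older's inequality gives $\cH\subset X$, so \eqref{eq} implies
\begin{equation}
\label{Ueig}
\E(U,\eta)=\langle U,\eta\rangle\qquad\mbox{ for every }\eta\in\cH .
\end{equation}
For a ground state, the solutions of \eqref{linintro} are by definition the elements of
\[
\ker Q=\{\phi\in\cH\,:\,Q(\phi,\eta)=0\mbox{ for every }\eta\in\cH\}.
\]
We denote by $\cH_{rad}$ the subspace of radial functions, and by $\cH_c$ that of bounded functions with compact support in $\Omega$. We also set
\[
\Lip(U)=\{g(U)\,:\,g \mbox{ Lipschitz},\ g(0)=0\}\subset\cH_{rad}.
\]

Let $K(x,y)=|U(x)-U(y)|^{p-2}|x-y|^{-N-\sigma}$. If $\rho<\rho'<R$, Lemma \ref{lm:profile} gives
\begin{equation}
\label{tail}
K(x,y)\asymp(1+|y|)^{-N-\sigma}\qquad\mbox{ for }|x|\le\rho,\ |y|\ge\rho' .
\end{equation}
In particular, if $\phi\in\cH$ vanishes near a sphere $\partial B_\rho\subset\Omega$, then $\phi\,1_{B_\rho}\in\cH$. We will also use that
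\begin{equation}
\label{disjoint}
\E(\phi,\eta)=Q(\phi,\eta)=-2\iint K(x,y)\,\phi(y)\,\eta(x)\,dx\,dy,\qquad\mbox{ if }\phi\,\eta=0 .
\end{equation}

For $\eps\ge0$ we introduce the nonlinear variant
\[
\E_{U,\eps}(w)=\int\big(|DU|+\eps\,|Dw|\big)^{p-2}|Dw|^2\,d\mu .
\]
The next proof adapts a well-known averaging argument for the fractional Sobolev inequality, usually attributed to Brezis. The point is to average only over points farther from the origin.

\begin{lm}[Weighted Sobolev inequality]
\label{lm:sobolev}
Let $1\le a<p^*/p$. There is a constant $C$, independent of the profile $U$ and of $\eps\ge0$, such that
\[
\big\|(U+\eps\,|w|)^{p-2}w^2\big\|_{L^a(\Omega)}\le C\,\E_{U,\eps}(w)
\]
for every measurable $w$ vanishing outside $\Omega$.
\end{lm}
\begin{proof}
The function $\varphi_b(t)=(b+\eps t)^{p-2}t^2$ is nondecreasing in $t$, nonincreasing in $b$, and satisfies $\varphi_b(2t)\le4\varphi_b(t)$. Set $h=\varphi_U(|w|)$ and
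\[
\Gamma(x)=\int_{\R^N}\frac{\varphi_{|U(x)-U(y)|}(|w(x)-w(y)|)}{|x-y|^{N+\sigma}}\,dy .
\]
By \eqref{split}, the $L^1$ norms of $h$ and $\Gamma$ are at most $C\,\E_{U,\eps}(w)$. If $|y|>|x|$, both $U(y)$ and $|U(x)-U(y)|$ are at most $U(x)$. Therefore
\[
h(x)\le4\,\varphi_{|U(x)-U(y)|}(|w(x)-w(y)|)+4\,h(y).
\]
We average over the ball of radius $\rho$ centered at $x+\rho\,x/|x|$ and get
\[
h(x)\le C\,\rho^\sigma\,\Gamma(x)+C\,\rho^{-N/a}\,\|h\|_a\qquad\mbox{ for every }\rho>0.
\]
If $h\in L^a$ and $h(x)>0$, we choose $\rho$ so that the last term equals $h(x)/2$. This gives
\[
h^{1+a\sigma/N}\le C\,\|h\|_a^{a\sigma/N}\,\Gamma .
\]
Thus the estimate for $a$ implies the estimate for $1+a\sigma/N$. Starting from $a=1$, these exponents increase to $p^*/p$, and we conclude by interpolation.
\end{proof}

We say that a sequence is {\it negligible} if it is bounded in $X$ and converges to $0$ in $L^\ell$ for every $p<\ell<p^*$. By interpolation, it is enough to check one such $\ell$.

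\begin{lm}[Compactness]
\label{lm:compact}
Let $q_n\to q$, and let $U_n$ be $q_n-$profiles converging in $X$ to a $q-$profile $U$. Suppose that $w_n$ vanishes outside $\Omega$, that $\E_{U_n,\eps_n}(w_n)\le C$ and that $\eps_nw_n$ is negligible. Then, up to a subsequence, $w_n$ converges to some $w\in\cH$ almost everywhere and in $L^1_{loc}$, and
\[
(U_n+\eps_n|w_n|)^{q_n-2}\,w_n^2\to U^{q-2}\,w^2\qquad\mbox{ in }L^1(\Omega).
\]
\end{lm}
\begin{proof}
By H\"older's inequality
\[
\F(w_n)\le\E_{U_n,\eps_n}(w_n)^{\frac p2}\left(\int(|DU_n|+\eps_n|Dw_n|)^p\,d\mu\right)^{\frac{2-p}2}\le C .
\]
So we may assume that $w_n\to w$ in $L^1_{loc}$, and that $w_n\to w$, $U_n\to U$ and $\eps_nw_n\to0$ almost everywhere. Fatou's Lemma gives $w\in\cH$.

Set $S_n=U_n+\eps_n|w_n|$. Take $a=q/p$ if $q>p$, and any $a\in(1,p^*/p)$ if $q=p$ (in which case $\Omega$ is bounded). By Lemma \ref{lm:sobolev}, $S_n^{p-2}w_n^2$ is bounded in $L^a(\Omega)$, and it converges almost everywhere. Moreover, $S_n^{q_n-p}\to U^{q-p}$ in $L^{a'}(\Omega)$. The product converges in $L^1(\Omega)$ by Vitali's Theorem.
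\end{proof}

\subsection{Linearized eigenvalues}
Lemma \ref{lm:compact} with $U_n=U$ and $\eps_n=0$ shows that $\langle\cdot,\cdot\rangle$ is a compact form on $\cH$. We call $\phi\in\cH\setminus\{0\}$ an {\it eigenfunction} with eigenvalue $\nu$ if $\E(\phi,\eta)=\nu\,\langle\phi,\eta\rangle$ for every $\eta\in\cH$. For radial $\phi$ it is enough to test with radial $\eta$, by rotation invariance.

If $\phi$ changes sign then $\E(|\phi|)<\E(\phi)$. Hence a first eigenfunction has constant sign and is not orthogonal to $U$. By \eqref{Ueig}, the eigenvalues in $\cH_{rad}$ are therefore
\[
1=\nu_1<\nu_2\le\nu_3\le\dots
\]
We say that $U$ is {\it stable} if $\nu_2\ge\gamma$. This is equivalent to
\begin{equation}
\label{stable}
\E(\phi)\ge\gamma\left(\langle\phi,\phi\rangle-\frac{\langle\phi,U\rangle^2}{\langle U,U\rangle}\right)\qquad\mbox{ for every }\phi\in\cH_{rad}.
\end{equation}
For $q>p$, it means that the radial Morse index of $Q$ is one.

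\begin{lm}
\label{lm:second}
Let $U$ be a symmetric decreasing local minimizer of $\F$ on $\{u\in X:\|u\|_q=1\}$. Then $U$ is a profile, and $Q(\phi)\ge0$ for every $\phi\in\cH$ with $\langle\phi,U\rangle=0$. In particular $U$ is stable.
\end{lm}
\begin{proof}
The Euler-Lagrange equation is \eqref{eq}. Let $\phi$ be as in the statement. By Taylor's formula, Lemma \ref{lm:taylor} and dominated convergence,
\[
\F(U+t\phi)=\Lambda+\frac{p\,(p-1)}2\,t^2\,\E(\phi)+o(t^2).
\]
By Fatou's Lemma,
\[
\|U+t\phi\|_q^q\ge1+\frac{q\,(q-1)}{2\Lambda}\,t^2\,\langle\phi,\phi\rangle+o(t^2).
\]
We insert both in $\F(U+t\phi)\ge\Lambda\,\|U+t\phi\|_q^p$, which holds for small $t$.
\end{proof}

Let $d\pi=U^q\,dx$. For $f\in L^2(\pi)$, we define $Gf\in\cH$ by
\[
\E(Gf,\eta)=\langle Uf,\eta\rangle\qquad\mbox{ for every }\eta\in\cH .
\]
Then $G1=U$, and an eigenfunction satisfies $\phi=\nu\,G(\phi/U)$.

\begin{lm}
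\label{lm:bounded}
Let $q>p$. There is $2<\ell<\infty$ such that $|Gf|\le C\,\|f\|_{L^\ell(\pi)}\,U$ for every $f\in L^\ell(\pi)$. Moreover, every eigenfunction satisfies $|\phi|\le C\,U$.
\end{lm}
\begin{proof}
Let $\chi=q/p$ and $Tf=Gf/U$. Lemma \ref{lm:sobolev} with $\eps=0$ and $a=\chi$ reads
\[
\|z\|^2_{L^{2\chi}(\pi)}\le C\,\E(Uz).
\]
Hence $T$ is bounded from $L^2(\pi)$ to $L^{2\chi}(\pi)$. For $k\ge0$ let $z_k=(Tf-k)_+$. Then
\[
\E(Uz_k)\le\E(Gf-kU,Uz_k)\le\Lambda\int|f|\,z_k\,d\pi,
\]
and so, for $k'>k$,
\[
(k'-k)\,\pi(\{Tf>k'\})^{\frac1{2\chi}}\le C\,\|f\|_{L^\ell(\pi)}\,\pi(\{Tf>k\})^{1-\frac1\ell-\frac1{2\chi}} .
\]
If $\ell>\max\{2,\chi'\}$, the exponent on the right is larger than the one on the left. Stampacchia's iteration, applied to $\pm f$, shows that $T$ is bounded from $L^\ell(\pi)$ to $L^\infty$. By the Riesz-Thorin Theorem, for $2\le a\le\ell$ it maps $L^a(\pi)$ into $L^b(\pi)$, with $1/a-1/b$ bounded below by a positive constant. Thus any solution of $f=\nu\,Tf$ in $L^2(\pi)$ is bounded.
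\end{proof}

\section{The second radial eigenfunction}
\label{sec:3}

\subsection{An oscillation theorem for matrices}
Let $d\ge2$. We take weights $m_1,\dots,m_d>0$, real numbers $V_1\le\dots\le V_d$, and coefficients $a_{ij}=a_{ji}>0$, $i\ne j$, such that
\begin{equation}
\label{mono}
a_{ik}<\min\{a_{ij},a_{jk}\}\qquad\mbox{ for }i<j<k,
\end{equation}
\begin{equation}
\label{four}
a_{ik}\,a_{jl}\le a_{il}\,a_{jk}\qquad\mbox{ for }i<j<k<l .
\end{equation}
The operator
\[
(Hu)_i=\sum_{j\ne i}a_{ij}\,m_j\,(u_i-u_j)+V_i\,u_i,\qquad u\in\R^d,
\]
is symmetric for the scalar product $(u,v)=\sum_i m_iu_iv_i$. By the Perron-Frobenius Theorem its lowest eigenvalue is simple, with a positive eigenvector $\xi$.

\begin{teo}
\label{teo:matrix}
Under these assumptions:
\begin{enumerate}
\item[{\it i)}] for every large $L$, the operator $L-H$ preserves the cone of nonnegative nonincreasing vectors;
\vskip.1cm
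\item[{\it ii)}] if $\phi$ is an eigenvector for the second eigenvalue of $H$, then, up to a change of sign, there is $k$ such that
\begin{equation}
\label{pattern}
\phi_i\ge0\ \mbox{ for }i\le k,\qquad\phi_i\le0\ \mbox{ for }i>k .
\end{equation}
\end{enumerate}
\end{teo}
\begin{proof}
The cone in {\it i)} is generated by the characteristic vectors of the sets $\{1,\dots,k\}$. The image of such a vector has components
\[
L-V_i-\sum_{j>k}a_{ij}m_j\quad\mbox{ for }i\le k,\qquad\qquad\sum_{j\le k}a_{ij}m_j\quad\mbox{ for }i>k .
\]
By \eqref{mono}, it lies in the cone if $L$ is large. This proves {\it i)}. Applying the powers of $L-H$ to a constant vector, we also see that $\xi$ is nonincreasing.

The proof of {\it ii)} is a connectedness argument. In the first two parts, we take a second eigenvector $\phi$ which satisfies \eqref{pattern} and show that all nearby vectors satisfy it too, for some $k$.

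By adding a constant to the $V_i$, we may assume $H\phi=0$. Set $B(u,u')=(Hu,u')$, $v=\phi_+$ and $z=\phi_-$. Both $v$ and $z$ are nonzero, since $(\phi,\xi)=0$. We take for $k$ the last index such that $\phi_k>0$. For vectors with disjoint supports we write
\[
[u,u']=-B(u,u')=\sum_{i\ne j}a_{ij}\,m_im_j\,u_iu'_j .
\]
As $Hv=Hz$, we have $B(z)=-[v,z]<0$. The form $B$ has only one negative eigenvalue, so
\begin{equation}
\label{reverse}
\widetilde B(u):=B(u)+\frac{B(u,z)^2}{[v,z]}\ge0\qquad\mbox{ for every }u\in\R^d .
\end{equation}
Moreover $\widetilde B(v,\cdot)=0$.
\vskip.2cm\noindent
\underline{\it Part 1: the positive part is nonincreasing.}
We identify $\R^k$ with the vectors supported in $\{1,\dots,k\}$. For $u\in\R^k$ we have $B(u,z)=-(g,u)$, where $g_i=\sum_{j>k}a_{ij}m_jz_j$. By \eqref{mono}, $g\in\R^k$ is positive and strictly increasing.

Let $v^*$ be the orthogonal projection of $v$ on the convex cone of nonincreasing vectors of $\R^k$. Then
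\begin{equation}
\label{proj}
(v-v^*,\eta)\le0\qquad\mbox{ for every nonincreasing }\eta\in\R^k,
\end{equation}
with equality if $\eta=v^*$ or if $\eta$ is constant. In particular $v^*\ne0$. Also $v^*\ge0$, because $(v^*)_+$ is in the cone and is not farther from $v$. By {\it i)}, the vector
\[
\eta_i=((L-H)v^*)_i-\frac{(g,v^*)}{[v,z]}\,g_i,\qquad 1\le i\le k,
\]
is strictly decreasing. We can thus apply \eqref{proj} to $\eta+\eps\,(v-v^*)$ with $\eps>0$ small. This gives
\[
-\eps\,(v-v^*,v-v^*)\ge(v-v^*,\eta)=-\widetilde B(v-v^*,v^*)=\widetilde B(v^*)\ge0 .
\]
Hence $v=v^*$, and so $\phi_i>0$ for every $i\le k$.
\vskip.2cm\noindent
\underline{\it Part 2: $\phi_d<0$, and $\phi_i<0$ for $i\ge k+2$.}
Let $i>k$ be such that $\phi_i=0$, and let $e_i$ be the $i-$th coordinate vector. The equation $(H\phi)_i=0$ reads
\begin{equation}
\label{zero}
[e_i,v]=[e_i,z].
\end{equation}

Suppose first that $i$ lies to the right of the support of $z$. Since $j\mapsto a_{ij}$ is strictly increasing for $j<i$, and $\xi$ is nonincreasing, we get
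\[
0=\sum_{j<i}a_{ij}m_j\phi_j<a_{ik}\sum_jm_j\phi_j\qquad\mbox{ and }\qquad0=(\xi,\phi)\ge\xi_k\sum_jm_j\phi_j .
\]
These are incompatible.

Suppose next that $z=z'+z''$, with $z'\ne0$ supported to the left of $i$ and $z''\ne0$ to the right. Set $\alpha=[v,z']$, $\beta=[v,z'']$ and $\theta=[z',z'']$. From $H\phi=0$ we obtain
\[
B(z')=\theta-\alpha,\qquad B(z'')=\theta-\beta,\qquad B(z',z'')=-\theta .
\]
On the plane spanned by $z'$ and $z''$, the form $B$ takes a negative value and is not negative definite. Its determinant is then nonpositive, that is
\[
1\le\frac\theta\alpha+\frac\theta\beta .
\]
The supports of $v,z',e_i,z''$ come in this order. Summing \eqref{mono} and \eqref{four} over them, we get respectively
\[
\theta\,[v,e_i]<\alpha\,[e_i,z'']\qquad\mbox{ and }\qquad\theta\,[v,e_i]\le\beta\,[z',e_i].
\]
The last three inequalities give $[v,e_i]<[z,e_i]$, in contradiction with \eqref{zero}.

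Therefore $i$ lies between the supports of $v$ and $z$. On this range the function $i\mapsto[e_i,v-z]/m_i$ is strictly decreasing, by \eqref{mono}. So there is at most one such index, as claimed.
\vskip.2cm\noindent
\underline{\it Part 3: conclusion.}
The set $\mathcal P$ of admissible data $(a,m,V)$ is convex in the variables $(\log a,m,V)$, hence connected. Let $\mathcal X$ be the set of pairs made of an element of $\mathcal P$ and a line in the corresponding second eigenspace. It is closed in $\mathcal P\times\mathbb{RP}^{d-1}$. The projection $\mathcal X\to\mathcal P$ is thus a closed surjective map, and its fibers are projective spaces. It follows that $\mathcal X$ is connected.

The subset of $\mathcal X$ where {\it ii)} holds is closed, and it is open by Parts 1 and 2. To see that it is not empty, take all the $V_i$ equal. Then $\xi$ is constant and $L-H$ preserves the cone of nonincreasing vectors orthogonal to $\xi$. This cone spans $\xi^\perp$, so one of its elements has a nonzero component in the second eigenspace. For large $L$, its normalized iterates under $L-H$ converge to a nonincreasing second eigenvector, which satisfies \eqref{pattern}.
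\end{proof}

\begin{oss}
For $(-\Delta)^s$, the counterpart of Part 1 can be obtained by Schwarz symmetrization, as in \cite{FW}. Symmetrization need not decrease the energy $\E$. This is why we use a projection instead.
\end{oss}

\subsection{Discretization}
In the rest of this section $U$ is a $q-$profile with $q>p$. By \eqref{split}, for $\phi\in\cH_{rad}$ we have
\[
\E(\phi)=\int_\Omega\int_\Omega A(|x|,|y|)\,|\phi(x)-\phi(y)|^2\,dM(x)\,dM(y)+\int_\Omega V\phi^2\,dM,
\]
where $A(r,t)=|1/U(r)-1/U(t)|^{p-2}\,\kappa(r,t)$. Let $F$ be the function of Lemma \ref{lm:kappa}. For $n\ge2$ and $0<r<t<R$ we set
\[
A_n(r,t)=A_n(t,r)=\left(\frac1n+\frac1{U(t)}-\frac1{U(r)}\right)^{p-2}\left(t+\frac1n\right)^{-N-\sigma}F\left(\frac{n-1}{n}\,\frac{r^2}{t^2}\right).
\]
Each $A_n$ is bounded, and $A_n$ increases to $A$. On $\{r<t\}$, the functions $A_n$ and $A$ are strictly increasing in $r$ and strictly decreasing in $t$. We claim that
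\begin{equation}
\label{fourA}
A_n(r_1,r_3)\,A_n(r_2,r_4)\le A_n(r_1,r_4)\,A_n(r_2,r_3)\qquad\mbox{ for }r_1<r_2<r_3<r_4 .
\end{equation}
Indeed, the middle factor of $A_n$ cancels. Each of the other two has the form $g(b(t)-b(r))$, with $b$ increasing and $\log g$ convex. For the first factor $b=1/U$, and we use $p\le2$. For the last one $b=\log$, and $g$ is a sum of exponentials with positive coefficients. Writing $b_i=b(r_i)$, the numbers $b_3-b_1$ and $b_4-b_2$ lie between $b_3-b_2$ and $b_4-b_1$, and the two pairs have the same sum. Convexity of $\log g$ gives \eqref{fourA}.

Fix radii $R_n<R$ increasing to $R$ and define
\[
\E_n(\phi)=\int_{B_{R_n}}\int_{B_{R_n}}A_n(|x|,|y|)\,|\phi(x)-\phi(y)|^2\,dM(x)\,dM(y)+\int_{B_{R_n}}V\phi^2\,dM .
\]
Divide $B_{R_n}$ into consecutive spherical shells $I_1,\dots,I_d$, the first being a ball. Let $\cH_n$ be the space of functions which are constant on each shell and vanish outside $B_{R_n}$. On $\cH_n$ we have
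\[
\E_n(\phi)=(H_n\phi,\phi),\qquad\langle\phi,\phi\rangle=\sum_iW_i\,m_i\,\phi_i^2,
\]
where $H_n$ is of the form considered above. Here $m_i=M(I_i)$, while $a_{ij}$, $V_i$ and $W_i$ are the $M-$averages of $2A_n$, $V$ and $\Lambda\,U^{q-p}$ over the shells. Conditions \eqref{mono} and \eqref{four} follow by averaging. Moreover, $V_i$ is nondecreasing and $W_i$ is decreasing.

\begin{lm}
\label{lm:discrete}
Let $S\subset\cH_{rad}$ be a finite dimensional subspace. The shells can be chosen so that:
\begin{enumerate}
\item[{\it i)}] there are linear maps $\Pi_n:S\to\cH_n$ such that $\Pi_n\phi\to\phi$ in $L^2(M)$ and $\E_n(\Pi_n\phi)\le(1+1/n)\,\E(\phi)$ for every $\phi\in S$;
\vskip.1cm
\item[{\it ii)}] if $\phi_n\in\cH_n$ and $\E_n(\phi_n)\le C$, then a subsequence converges to some $\phi\in\cH_{rad}$, almost everywhere and in the norm of $\langle\cdot,\cdot\rangle$. Along this subsequence $\E(\phi)\le\liminf\E_n(\phi_n)$.
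\end{enumerate}
\end{lm}
\begin{proof}
The form $\E_n$ is continuous on $L^2(B_{R_n})$ and $\E_n\le\E$. So {\it i)} holds if the shells are thin enough and $\Pi_n$ takes the $M-$average on each of them.

In {\it ii)}, the sequence is bounded in $L^2(M)$, since $V\ge V(0)>0$. Fix $\rho<R$ and divide $B_\rho$ into shells $I=\{t-h<|x|<t\}$ of equal width $h$. We have $M(I)\ge c\,t^{N-1}h$. By Lemma \ref{lm:kappa}, for $n$ large depending on $h$, we have $A_n\ge c\,t^{1-N}h^{-1-\sigma}$ on $I\times I$. Here $c$ depends on $\rho$ but not on $h$. Denoting by $(\phi_n)_I$ the $M-$average on $I$, we obtain
\[
\limsup_{n\to\infty}\sum_I\int_I|\phi_n-(\phi_n)_I|^2\,dM\le C_\rho\,h^\sigma .
\]
As $h$ is arbitrarily small, the sequence is precompact in $L^2(B_\rho)$. Since $U^{q-p}(\rho)\to0$ as $\rho\to R$, it is precompact for $\langle\cdot,\cdot\rangle$ as well. The last assertion is Fatou's Lemma.
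\end{proof}

\subsection{Back to the linearized operator}
The following is the main result of this section.

\begin{teo}[Oscillation]
\label{teo:osc}
There are a radial eigenfunction $\phi$ with eigenvalue $\nu_2$ and a radius $r_0\in(0,R)$ such that $\phi\ge0$ in $B_{r_0}$ and $\phi\le0$ outside $B_{r_0}$.
\end{teo}
\begin{proof}
We use Lemma \ref{lm:discrete}, with $S$ spanned by the first two radial eigenfunctions. Let $\nu_{1,n}\le\nu_{2,n}$ be the first two eigenvalues of $\E_n$ relative to $\langle\cdot,\cdot\rangle$ on $\cH_n$, with orthonormal eigenvectors $\xi_n$ and $\phi_n$. By the min-max principle, $\limsup\nu_{j,n}\le\nu_j$ for $j=1,2$.

By the same principle, $0$ is the second eigenvalue of $H_n-\nu_{2,n}W$, with eigenvector $\phi_n$. The potential $V_i-\nu_{2,n}W_i$ is nondecreasing. By Theorem \ref{teo:matrix}, we may assume that $\phi_n\ge0$ in some ball $B_{r_n}$ and $\phi_n\le0$ outside.

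Along a subsequence we have $r_n\to r_0\in[0,R]$, $\xi_n\to\xi$ and $\phi_n\to\phi$. The limits are orthonormal, with $\E(\xi)\le1$ and $\E(\phi)\le\nu_2$. Hence $\xi$ is a multiple of $U$, and then $\phi$ is an eigenfunction for $\nu_2$. It has the required signs, and $0<r_0<R$ because $\langle\phi,U\rangle=0$.
\end{proof}

The space $\cH$ was defined by finiteness of the energy, and we have no lower bound on $|U'|$. So it is not clear a priori that $\cH$ has a dense subset of regular functions. The same discretization settles this point in the radial case.

\begin{prop}[Density]
\label{prop:density}
The set $\Lip(U)$ is dense in $\cH_{rad}$. Moreover, radial eigenfunctions are continuous on $\R^N$.
\end{prop}
\begin{proof}
We first show that if $f$ is bounded and $U^{q-p+1}f$ is symmetric decreasing, then so is $Gf$. We use Lemma \ref{lm:discrete} with $S$ spanned by $Gf$. The minimizer $w_n$ of $\E_n(w)-2\,\langle Uf,w\rangle$ on $\cH_n$ solves $H_nw_n=b$, where $b$ is the vector of the $M-$averages of $\Lambda\,U^{q-p+1}f$. Since $H_n$ is positive definite, for large $L$ we have
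\[
H_n^{-1}=\sum_{j=0}^\infty L^{-j-1}\,(L-H_n)^j .
\]
By Theorem \ref{teo:matrix} {\it i)}, $w_n$ is symmetric decreasing. By Lemma \ref{lm:discrete}, a subsequence converges to the minimizer of $\E(w)-2\,\langle Uf,w\rangle$ on $\cH_{rad}$, which is $Gf$.

Now let $f=g(U)$ with $g$ Lipschitz. For large $C$, the functions $t\mapsto t^{q-p+1}(C\pm g(t))$ are nonnegative and nondecreasing on $[0,U(0)]$. Thus both $C\,U+Gf$ and $C\,U-Gf$ are symmetric decreasing. This means that $|Gf|\le C\,U$ and $|Gf(x)-Gf(y)|\le C\,|U(x)-U(y)|$, that is $Gf\in\Lip(U)$.

By Lemma \ref{lm:profile}, such functions $f$ are dense among the radial functions of $L^\ell(\pi)$, for every finite $\ell$. If $\eta\in\cH_{rad}$ satisfies $\E(Gf,\eta)=\langle Uf,\eta\rangle=0$ for all of them, then $\eta=0$. This proves the density. Finally, by Lemma \ref{lm:bounded}, a radial eigenfunction $\phi=\nu\,G(\phi/U)$ is a uniform limit of elements of $\Lip(U)$.
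\end{proof}

\section{Nondegeneracy}
\label{sec:4}

In this section $U$ is a $q-$profile with $p<q<p^*$.

\subsection{Differentiating the equation}
In a ball we do not expect $\nabla U$ to belong to $\cH$, so we first localize it. If $\eta\in\cH_c$, then by \eqref{tail} the integrals defining $\E(w,\eta)$ and $Q(w,\eta)$ converge absolutely as soon as $(1+|x|)^{-N-\sigma}w\in L^1(\R^N)$ and $\zeta w\in\cH$ for every $\zeta\in C_0^\infty(\Omega)$.

\begin{lm}
\label{lm:diff}
We have $U\in W^{1,1}_{loc}(\R^N)$ and $(1+|x|)^{1-N-\sigma}\,|\nabla U|\in L^1(\R^N)$. For every $\zeta\in C_0^\infty(\Omega)$ and every unit vector $e$, the functions $\zeta\,\partial_eU$ and $\zeta\,x\cdot\nabla U$ belong to $\cH$. For every $\eta\in\cH_c$,
\begin{equation}
\label{diff}
Q(\partial_eU,\eta)=0,\qquad Q(x\cdot\nabla U,\eta)=\frac\sigma{p-1}\int_\Omega\big(\Lambda\,U^{q-1}-\omega\,U^{p-1}\big)\,\eta\,dx .
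\end{equation}
If $R=\infty$, then $\partial_eU\in\ker Q$.
\end{lm}
\begin{proof}
Let $Y(x)=e$ or $Y(x)=x$. When $R=\infty$ and $Y=e$, we also allow $\zeta\equiv1$. For small $t>0$ we set $u_t(x)=U(x+t\,\zeta(x)Y(x))$, so that $u_t-U$ is negligible as $t\to0$. We also set
\[
\cR(u)[\eta]=\int J_p(Du)\,D\eta\,d\mu-\Lambda\int J_q(u)\,\eta\,dx .
\]
\underline{\it Part 1: energy estimate.}
The map $x\mapsto x+t\,\zeta Y$ is a diffeomorphism which preserves $\Omega$. It changes volumes and distances by factors $1+O(t)$. By changing variables in \eqref{eq}, we get
\[
|\cR(u_t)[\eta]|\le C\,t\left(\int|Du_t|^{p-1}|D\eta|\,d\mu+\int u_t^{q-1}|\eta|\,dx\right),\qquad\eta\in X .
\]
Take $\eta=u_t-U$ and let $d_t^2=\E_{U,1}(u_t-U)$. By the Cauchy-Schwarz inequality and the boundedness of $U$, the right-hand side is at most $C\,t\,d_t$. Since $\cR(U)=0$, Lemma \ref{lm:taylor} gives
\begin{equation}
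\label{dt}
c\,d_t^2\le C\int_\Omega(U+|u_t-U|)^{q-2}\,|u_t-U|^2\,dx+C\,t\,d_t .
\end{equation}
As $U$ is bounded and monotone, we have $u_t-U=O(t)$ in $L^1_{loc}$. If $d_t/t\to\infty$ along a sequence, we can apply Lemma \ref{lm:compact} to $(u_t-U)/d_t$, with $\eps=d_t$, and the limit is $0$. Dividing \eqref{dt} by $d_t^2$, we reach a contradiction. Hence $d_t=O(t)$.

We now apply Lemma \ref{lm:compact} to $w_t=(u_t-U)/t$, with $\eps=t$. Along a sequence, $w_t$ converges almost everywhere and in $L^1_{loc}$ to an element of $\cH$, which must be the distribution $\zeta\,Y\cdot\nabla U$. In particular $U\in W^{1,1}_{loc}(\Omega)$. Since $U$ is continuous, bounded and monotone in $r$, the first two assertions follow.
\vskip.2cm\noindent
\underline{\it Part 2: the equations.}
For $\eta\in\cH$ we can write
\[
\frac1t\,\cR(u_t)[\eta]=\int a_t\,Dw_t\,D\eta\,d\mu-\Lambda\int_\Omega b_t\,w_t\,\eta\,dx,
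\]
where $a_t$ and $b_t$ are difference quotients of $J_p$ and $J_q$. By Lemma \ref{lm:taylor} we have $a_t\le C\,|DU|^{p-2}$ and $b_t\le C\,U^{p-2}$. So $\sqrt{a_t}\,D\eta$ and $\sqrt{b_t}\,\eta$ converge strongly in $L^2$. The functions $\sqrt{a_t}\,Dw_t$ and $\sqrt{b_t}\,w_t$ are bounded in $L^2$ and converge almost everywhere, hence weakly. Therefore
\begin{equation}
\label{limit}
\frac1t\,\cR(u_t)[\eta]\to(p-1)\,Q(\zeta\,Y\cdot\nabla U,\eta).
\end{equation}
If $R=\infty$, $Y=e$ and $\zeta\equiv1$, then $\cR(u_t)=0$, and we obtain $\partial_eU\in\ker Q$.

Now let $\eta\in\cH_c$ be supported in $B_\rho$. Choose $\zeta=1$ on $B_{\rho'}$, with $\rho<\rho'<R$. The function $U_t(x)=U(x+t\,Y(x))$ agrees with $u_t$ on $B_{\rho'}$, so
\[
\cR(U_t)[\eta]-\cR(u_t)[\eta]=2\int_{B_\rho}\int_{\R^N\setminus B_{\rho'}}\frac{J_p(U_t(x)-U_t(y))-J_p(U_t(x)-u_t(y))}{|x-y|^{N+\sigma}}\,\eta(x)\,dy\,dx .
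\]
Here the arguments of $J_p$ stay away from $0$, and $(U_t-u_t)/t\to(1-\zeta)\,Y\cdot\nabla U$ in $L^1((1+|y|)^{-N-\sigma}dy)$. After division by $t$, this expression thus converges to $(p-1)\,Q((1-\zeta)\,Y\cdot\nabla U,\eta)$. On the other hand, by translating or scaling \eqref{eq},
\[
\cR(U_t)[\eta]=(\alpha_t-1)\int\big(\Lambda\,U_t^{q-1}-\omega\,U_t^{p-1}\big)\,\eta\,dx,
\]
with $\alpha_t=1$ for $Y=e$ and $\alpha_t=(1+t)^\sigma$ for $Y=x$. Together with \eqref{limit}, this gives \eqref{diff}.
\end{proof}

\subsection{Radial functions}

\begin{teo}
\label{teo:radial}
We have $\nu_2\ne\gamma$. In particular, if $U$ is stable then $\nu_2>\gamma$.
\end{teo}
\begin{proof}
Suppose that $\nu_2=\gamma$, and take $\phi$ and $r_0$ from Theorem \ref{teo:osc}. Then $\phi\in\ker Q$. It is continuous and $|\phi|\le C\,U$, by Proposition \ref{prop:density} and Lemma \ref{lm:bounded}. For $b<q-1$, the function $U^b-U(r_0)^{b-q+1}\,U^{q-1}$ is negative in $B_{r_0}$ and positive for $r_0<|x|<R$. Since $\int U^{q-1}\phi\,dx=0$, the choices $b=p-1$ and $b=p-2$ give
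\begin{equation}
\label{moments}
\int_\Omega U^{p-1}\phi\,dx<0\qquad\mbox{ and }\qquad-\infty\le\int_\Omega\phi\,dM<0 .
\end{equation}
\underline{\it Part 1: a Hopf-type lemma.}
We show that there are $r_1<R$ and $c_0>0$ such that
\begin{equation}
\label{hopf}
\phi\le-c_0\,U\qquad\mbox{ outside }B_{r_1}.
\end{equation}
Choose $\rho_0\in(r_0,R)$ such that $\int_{B_{\rho_0}}\phi\,dM<0$ and $\gamma\,\Lambda\,U(\rho_0)^{q-p}<V(0)$. The second condition implies that $Q(\eta)>0$ for every nonzero $\eta\in\cH$ vanishing on $B_{\rho_0}$. By the monotonicity of $A$, for $\rho_0\le\rho<t<R$ we have
\begin{equation}
\label{pull}
\int_{B_\rho}A(|y|,t)\,\phi(y)\,dM(y)\le A(r_0,t)\int_{B_\rho}\phi\,dM<0 .
\end{equation}
The function $\phi$ can not vanish identically outside $B_{\rho_0}$. Otherwise, \eqref{disjoint} and \eqref{pull} would give $Q(\phi,\eta)>0$ for any nonzero $0\le\eta\in\Lip(U)$ vanishing on $B_{\rho_0}$. So we can find $\rho_0<\rho_1<r_1<\rho_2<R$ such that $\phi<0$ on $[\rho_1,\rho_2]$.

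By \eqref{tail}, $A(r,t)\le C\,A(r_0,t)$ for $r\le\rho_1$ and $t\ge r_1$. Hence, if $c_0$ is small, the function $\psi_0=\phi+c_0U$ is negative on $[\rho_1,\rho_2]$ and
\[
\int_{B_{\rho_1}}A(|y|,t)\,\psi_0(y)\,dM(y)\le0\qquad\mbox{ for }r_1\le t<R .
\]
Let $\eta=(\psi_0)_+\,1_{\R^N\setminus B_{r_1}}\in\cH$. The function $\psi_0-\eta$ vanishes where $\eta>0$ and is nonpositive outside $B_{\rho_1}$. By \eqref{disjoint} we get $Q(\psi_0-\eta,\eta)\ge0$. Thus
\[
Q(\eta)\le Q(\psi_0,\eta)=c_0\,(1-\gamma)\,\langle U,\eta\rangle\le0 .
\]
This forces $\eta=0$, which is \eqref{hopf}.
\vskip.2cm\noindent
\underline{\it Part 2: a Kato-type inequality.}
By \eqref{moments} we can fix $0<c<c_0$ such that $\psi=\phi+c\,U$ satisfies
\begin{equation}
\label{psimoment}
\int_\Omega U^{p-1}\psi\,dx<0 .
\end{equation}
Observe that $\psi<0$ on $[\rho_1,R)$ and that $\E(\psi,\eta)=\langle\gamma\phi+cU,\eta\rangle$ for every $\eta\in\cH$. Take $\eps_0>0$ with $\psi\le-3\eps_0$ on $[\rho_1,\rho_2]$. For $0<\eps<\eps_0$ we set
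\[
E_\eps=\{x\in\R^N\,:\,|x|\ge r_1,\ \psi(x)\ge-\eps\},\qquad v_\eps=(\psi+\eps)\,1_{\R^N\setminus E_\eps}.
\]
We have $v_\eps=(\psi+\eps)_+1_{B_{r_1}}-(\psi_--\eps)_+$. By \eqref{tail} and the bound $|\psi|\le C\,U$, it follows that $v_\eps\in\cH_c$ and $|v_\eps|\le C\,U$. We claim that for every $0\le\eta\in\cH_c$
\begin{equation}
\label{kato}
\E(v_\eps,\eta)\ge\big\langle\gamma\phi+cU,\ \eta\,1_{\Omega\setminus E_\eps}\big\rangle-C\int_{E_\eps}\frac{\eta}{(1+|x|)^{N+\sigma}}\,dx,
\end{equation}
with $C$ independent of $\eps$ and $\eta$.

Let $\tau>0$ be such that $\tau\eta\le\eps_0$. We split $\eta=\eta_1+\eta_2$, with
\[
\eta_2=\left(\eta+\frac{v_\eps}\tau\right)_+1_{\R^N\setminus B_{r_1}} .
\]
Both parts are nonnegative and belong to $\cH_c$. Moreover $\eta_2=0$ on $B_{\rho_2}$ and $\eta_1=0$ on $E_\eps$.

Write $v_\eps=\psi+\eps-(\psi+\eps)\,1_{E_\eps}$. The constant contributes $\omega\,\eps\int\eta_1\,dM\ge0$ to $\E(v_\eps,\eta_1)$. By \eqref{disjoint}, the last term also gives a nonnegative contribution. Hence
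\[
\E(v_\eps,\eta_1)\ge\E(\psi,\eta_1)=\langle\gamma\phi+cU,\eta_1\rangle .
\]
Next, the function $z=v_\eps+\tau\,(\eta-\eta_2)$ vanishes where $\eta_2>0$. It is nonpositive outside $B_{\rho_1}$ and bounded above by $\sup\psi+2\eps_0$. By \eqref{disjoint} and \eqref{tail},
\[
\E(v_\eps,\eta_2)=\E(z,\eta_2)+\tau\,\E(\eta_2-\eta,\eta_2)\ge-C\int\frac{\eta_2}{(1+|x|)^{N+\sigma}}\,dx-\frac\tau4\,\E(\eta).
\]
We add the two estimates and let $\tau\to0$. Since $\eta_2\to\eta\,1_{E_\eps}$ pointwise, we obtain \eqref{kato}.
\vskip.2cm\noindent
\underline{\it Part 3: a Pohozaev-type inequality.}
Let $w=-x\cdot\nabla U\ge0$. We use \eqref{kato} with $\eta=\min\{\zeta w,k\}$, where $\zeta\in C_0^\infty(\Omega)$, $0\le\zeta\le1$ and $\zeta=1$ on $B_\rho$. We let $k\to\infty$ and then $\rho\to R$. By Lemma \ref{lm:diff} and \eqref{tail}, we find that \eqref{kato} holds for $\eta=w$. Its left-hand side is given by \eqref{diff}:
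\[
\E(v_\eps,w)=\gamma\,\langle w,v_\eps\rangle+\frac\sigma{p-1}\int_\Omega\big(\omega\,U^{p-1}-\Lambda\,U^{q-1}\big)\,v_\eps\,dx .
\]
We now let $\eps\to0$. The sets $E_\eps\cap\Omega$ decrease to the empty set, $w=0$ outside $\Omega$, and $v_\eps\to\psi$ pointwise. An integration by parts gives $\int w\,U^{q-1}dx=N/q$, so dominated convergence applies. We get
\[
\gamma\,\langle w,\psi\rangle+\frac\sigma{p-1}\int_\Omega\big(\omega\,U^{p-1}-\Lambda\,U^{q-1}\big)\,\psi\,dx\ge\langle\gamma\phi+cU,w\rangle .
\]
Since $\langle w,U\rangle=\Lambda N/q$ and $\int U^{q-1}\psi\,dx=c$, this is the same as
\[
c\,\Lambda\left(\frac{N\,(q-p)}q-\sigma\right)+\sigma\,\omega\int_\Omega U^{p-1}\psi\,dx\ge0 .
\]
The first term is negative, because $q<p^*$. The second one is nonpositive by \eqref{psimoment}. This is the desired contradiction.
\end{proof}

\subsection{The full kernel}

\begin{teo}[Nondegeneracy]
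\label{teo:nondeg}
Let $U$ be a symmetric decreasing ground state. Then $\ker Q=\{0\}$ if $R<\infty$, and $\ker Q=\mathrm{span}\{\partial_1U,\dots,\partial_NU\}$ if $R=\infty$.
\end{teo}
\begin{proof}
Fix a unit vector $e$. Let $P=\{x\cdot e>0\}$, let $y^*$ be the reflection of $y$ across $\partial P$, and set $K^*(x,y)=K(x,y^*)$. As $U$ is radial, we have $K\ge K^*$ on $P\times P$, with strict inequality for almost every $x,y\in P\cap\Omega$. If $u$ and $\eta$ are odd under the reflection, then
\begin{equation}
\label{odd}
\E(u,\eta)=2\iint_{P\times P}(K-K^*)\,Du\,D\eta\,dx\,dy+\int_{P\cap\Omega}\left(8\int_PK^*(x,y)\,dy+2\,\omega\,U^{p-2}\right)u\,\eta\,dx .
\end{equation}
Moreover, $Q\ge0$ on the odd elements of $\cH$, by Lemma \ref{lm:second}.

Let $\phi\in\ker Q$ be odd. We show that it is a multiple of $\partial_eU$. For $t\ge0$ and $\eps>0$, set $u=\phi+t\,\partial_eU$ and let $\eta$ be the odd function equal to $(u-\eps)_+$ on $P$. On $P$ we have $u\le\phi\le C\,U$, by Lemma \ref{lm:bounded}. So $\eta$ is bounded with compact support in $\Omega$, and $\eta\in\cH_c$ by \eqref{odd} and Lemma \ref{lm:diff}. From \eqref{diff} and \eqref{odd} we get
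\[
0=Q(u,\eta)\ge Q(\eta)+4\iint_{P\times P}(K-K^*)\,(u(x)-\eps)_+\,(u(y)-\eps)_-\,dx\,dy-\gamma\,\langle\eps,|\eta|\rangle .
\]
Here $Q(\eta)\ge0$, and the last term tends to $0$ with $\eps$, because $\eps\,|\eta|\le\phi^2$. By Fatou's Lemma, $u$ does not change sign in $P$. By considering $-\phi$, we see that the same holds for every $t\in\R$. If we choose $t$ such that $\int_PU^{q-1}u\,dx=0$, we obtain $u=0$.

Now let $\phi\in\ker Q$ be arbitrary. For every $e$, its odd part belongs to $\ker Q$, so it is a multiple of $\partial_eU$. If $R<\infty$, a nonzero multiple would give $|U'|\le C\,U$ on $(0,R)$, which is impossible since $U(R)=0$. If $R=\infty$, we subtract from $\phi$ its $\langle\cdot,\cdot\rangle-$orthogonal projection on the span of the $\partial_iU$, which lies in $\ker Q$ by Lemma \ref{lm:diff}. In both cases we are left with an element of $\ker Q$ whose odd parts all vanish. It is radial, and it is zero because $\nu_1<\gamma<\nu_2$.
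\end{proof}

\section{Uniqueness}
\label{sec:5}

We now know that {\it every stable profile satisfies $\nu_2>\gamma$}. For $q>p$ this is Theorem \ref{teo:radial}, and for $q=p$ it holds because $\gamma=\nu_1$. The next three lemmas take the place of the Implicit Function Theorem.

\begin{lm}[Strict minimality]
\label{lm:strict}
Let $q_n\to q$, and let $U_n$ be $q_n-$profiles converging in $X$ to a stable $q-$profile $U$. Let $u_n\ne U_n$ be radial functions such that $\|u_n\|_{q_n}=1$ and $u_n-U_n$ is negligible. Then $\F(u_n)>\F(U_n)$ for all large $n$.
\end{lm}
\begin{proof}
Suppose that $\F(u_n)\le\F(U_n)=:\Lambda_n$ along a subsequence. Write $u_n=U_n+\eps_nw_n$, with $\eps_n^2=\E_{U_n,1}(u_n-U_n)$. Then $\E_{U_n,\eps_n}(w_n)=1$, and Lemma \ref{lm:compact} provides a limit $w\in\cH_{rad}$. By Taylor's formula and \eqref{eq},
\begin{align}
\frac{\F(u_n)-\F(U_n)}p&=\Lambda_n\,\eps_n\int_\Omega U_n^{q_n-1}w_n\,dx+\eps_n^2\int a_n\,|Dw_n|^2\,d\mu,\nonumber\\
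\label{constraint}
0&=\eps_n\int_\Omega U_n^{q_n-1}w_n\,dx+\eps_n^2\int_\Omega b_n\,w_n^2\,dx,
\end{align}
where
\[
\begin{split}
a_n&=(p-1)\int_0^1(1-t)\,|DU_n+t\,\eps_nDw_n|^{p-2}\,dt,\\
b_n&=(q_n-1)\int_0^1(1-t)\,|U_n+t\,\eps_nw_n|^{q_n-2}\,dt .
\end{split}
\]
By Lemmas \ref{lm:taylor} and \ref{lm:compact}, we obtain
\[
0<c\le\int a_n\,|Dw_n|^2\,d\mu\le\Lambda_n\int_\Omega b_n\,w_n^2\,dx\longrightarrow\frac{q-1}2\,\langle w,w\rangle .
\]
Thus $w\ne0$, and Fatou's Lemma gives $Q(w)\le0$. Since $\eps_nw_n\to0$ and $w_n\to w\ne0$, we have $\eps_n\to0$. We divide \eqref{constraint} by $\eps_n$ and pass to the limit. This is allowed because $U_n^{q_n-1}|w_n|\le S_n^{q_n}+S_n^{q_n-2}w_n^2$, with $S_n=U_n+\eps_n|w_n|$, and the right-hand side converges in $L^1$. We find $\langle w,U\rangle=0$, which contradicts $\nu_2>\gamma$.
\end{proof}

\begin{lm}[Limits]
\label{lm:limits}
Let $R<\infty$ and $q_n\to q\in[p,p^*)$. If $U_n$ are stable $q_n-$profiles with $\F(U_n)\le C$, then a subsequence converges in $X$ to a stable $q-$profile.
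\end{lm}
\begin{proof}
A subsequence converges to some $U$, weakly in $X$ and strongly in $L^\ell$ for $\ell<p^*$. By convexity and \eqref{eq},
\[
\F(U_n)-\F(U)\le p\,\F(U_n)\int_\Omega U_n^{q_n-1}(U_n-U)\,dx\to0 .
\]
So $U_n\to U$ in $X$, and $U$ is a $q-$profile. If $q=p$ it is stable. If $q>p$, we write \eqref{stable} for $U_n$ with the function $g(U_n)$, where $g$ is Lipschitz and $g(0)=0$. We can pass to the limit, because
\[
|DU_n|^{p-2}\,|Dg(U_n)|^2\le C\,|DU_n|^p\qquad\mbox{ and }\qquad|g(U_n)|\le C\,U_n .
\]
Thus \eqref{stable} holds on $\Lip(U)$, and then on $\cH_{rad}$ by Proposition \ref{prop:density}.
\end{proof}

\begin{lm}[Persistence]
\label{lm:persist}
Let $U$ be a stable $q-$profile of $B_R$, with $q>p$. Suppose that either
\begin{enumerate}
\item[{\it a)}] $R_n=R<\infty$ and $q_n\to q$; or
\item[{\it b)}] $R=\infty$, the radii $R_n$ are finite and diverge, and $q_n=q$.
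\end{enumerate}
Then for large $n$ there are stable $q_n-$profiles $U_n$ of $B_{R_n}$ such that $U_n\to U$ in $L^q$. In case {\it a)}, they satisfy $\F(U_n)\le\F(U/\|U\|_{q_n})$.
\end{lm}
\begin{proof}
We apply Lemma \ref{lm:strict} to the constant sequence $U$. It gives $\eps>0$ such that $U$ is the only radial $u\in X$ with
\begin{equation}
\label{only}
\|u\|_q=1,\qquad\|u-U\|_q\le\eps,\qquad\F(u)\le\F(U).
\end{equation}
Let us minimize $\F$ among the symmetric decreasing $u\in\widetilde W^{s,p}_0(B_{R_n})$ such that $\|u\|_{q_n}=1$ and $\|u-U\|_q\le\eps$. For large $n$, the function $(U-U(R_n))_+$, once normalized, is admissible and has energy at most $\F(U)+o(1)$. In case {\it a)} this competitor is $U/\|U\|_{q_n}$. By compactness there is a minimizer $U_n$, and every limit point of $U_n$ satisfies \eqref{only}. Hence $U_n\to U$ in $L^q$.

For large $n$ we thus have $\|U_n-U\|_q<\eps$. Let $u\in\widetilde W^{s,p}_0(B_{R_n})$ be close to $U_n$, with $\|u\|_{q_n}=1$. Schwarz symmetrization does not increase $L^q$ distances, so the symmetrization $u^*$ of $|u|$ is admissible. By the fractional P\'olya-Szeg\H{o} inequality (see \cite[Appendix A]{FS}), we have $\F(u)\ge\F(u^*)\ge\F(U_n)$. By Lemma \ref{lm:second}, $U_n$ is a stable profile.
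\end{proof}

We can now prove the first main result.

\begin{teo}[Uniqueness]
\label{teo:unique}
Assume \eqref{standing} and let $p<q<p^*$. Then $\Omega$ has exactly one stable $q-$profile $U$. The ground states are $\pm U$ if $R<\infty$, and the translates of $\pm U$ if $R=\infty$.
\end{teo}
\begin{proof}
By symmetrization and compactness, \eqref{min} has a symmetric decreasing solution. It is a stable profile by Lemma \ref{lm:second}. The rest of the proof is in three parts.
\vskip.2cm\noindent
\underline{\it Part 1: stable profiles of a ball.}
Let $R<\infty$, and suppose that there are two distinct stable $q_0-$profiles for some $q_0\in(p,p^*)$. Fix $\ell\in(q_0,p^*)$ and $C_0$ such that $\|u\|_\ell\le C_0\,\F(u)^{1/p}$ on $X$. For $u\ne0$ and $p\le q\le q_0$, we define
\[
\Theta_q(u)=\frac{\log\big(C_0\,\F(u)^{1/p}\big)-\log\|u\|_q}{1/q-1/\ell}=\frac{\log\big(C_0\,\F(u)^{1/p}/\|u\|_\ell\big)}{1/q-1/\ell}-\frac{\log\|u\|_q-\log\|u\|_\ell}{1/q-1/\ell}.
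\]
This quantity does not change if $u$ is multiplied by a constant. Since $\log\|u\|_q$ is a convex function of $1/q$, the second expression shows that $\Theta_q(u)$ is nondecreasing in $q$.

Let $\overline\Theta$ be the larger of the values of $\Theta_{q_0}$ at the two profiles. Let $I$ be the set of those $q\in[p,q_0]$ for which there are two distinct stable $q-$profiles with $\Theta_q\le\overline\Theta$. Then $q_0\in I$.

The set $I$ is closed. Indeed, let $q_n\in I$ converge to $q$, and let $U_n\ne U_n'$ be corresponding profiles. The bound on $\Theta_{q_n}$ gives a bound on $\F$. By Lemma \ref{lm:limits}, along a subsequence they converge in $X$ to stable $q-$profiles $U$ and $U'$, with $\Theta_q\le\overline\Theta$. If $U=U'$, Lemma \ref{lm:strict} would give both $\F(U_n')>\F(U_n)$ and $\F(U_n)>\F(U_n')$ for large $n$. So $U\ne U'$ and $q\in I$.

Let $\bar q=\min I$ and suppose that $\bar q>p$. We take $q_n<\bar q$ converging to $\bar q$, and apply Lemma \ref{lm:persist} {\it a)} to each of the two $\bar q-$profiles $U$. For large $n$ we obtain two distinct stable $q_n-$profiles, each of which satisfies
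\[
\Theta_{q_n}(U_n)\le\Theta_{q_n}(U)\le\Theta_{\bar q}(U)\le\overline\Theta .
\]
This contradicts the minimality of $\bar q$. Therefore $p\in I$.

But a $p-$profile is a positive Dirichlet eigenfunction of $(-\Delta_p)^s$, normalized in $L^p$. On a bounded open set the first eigenvalue is simple and the eigenfunctions of all other eigenvalues change sign, see \cite[Theorem 2.8]{BP}. So there is only one $p-$profile, a contradiction.
\vskip.2cm\noindent
\underline{\it Part 2: stable profiles of $\R^N$.}
By Lemma \ref{lm:persist} {\it b)}, two distinct stable $q-$profiles of $\R^N$ would produce two distinct stable $q-$profiles of a large ball. This is excluded by Part 1.
\vskip.2cm\noindent
\underline{\it Part 3: ground states.}
A ground state $u$ has constant sign, since otherwise $\F(|u|)<\F(u)$. Let us assume $u\ge0$. Its symmetrization $u^*$ is also a ground state, hence $u^*=U$ and $\Phi_{s,p}(u)=\Phi_{s,p}(u^*)$. For $p>1$, this equality implies that $u$ is a translate of $u^*$, by the strict rearrangement inequality of Frank and Seiringer.\footnote{See \cite[Theorem A.1 and Lemma A.2]{FS}. The lemma treats integrable, strictly decreasing radial kernels. Since $|x|^{-N-sp}$ is a superposition of Gaussians, it covers every value of $sp$.} If $R<\infty$ the translation is trivial, because $U$ is positive in the whole of $B_R$.
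\end{proof}

Theorems \ref{teo:unique} and \ref{teo:nondeg} give the two results stated in the Introduction.

\begin{oss}
For $p>2$, the factor $|1/U(r)-1/U(t)|^{p-2}$ grows away from the diagonal and satisfies the reverse of \eqref{fourA}. Thus the restriction $p\le2$ is essential to the method of Section \ref{sec:3}.
\end{oss}

\appendix

\section{Two useful computations}
\label{sec:A}

\begin{lm}
\label{lm:taylor}
Let $\ell>1$. For $(a,b)\in\R^2\setminus\{0\}$ we have
\[
\int_0^1|a+t\,b|^{\ell-2}\,dt\asymp\int_0^1(1-t)\,|a+t\,b|^{\ell-2}\,dt\asymp(|a|+|b|)^{\ell-2}.
\]
The constants are uniform for $\ell$ in a compact subset of $(1,\infty)$.
\end{lm}
\begin{proof}
By homogeneity we may assume $|a|+|b|=1$. Since $\ell-2>-1$, both integrals are positive continuous functions of $(a,b,\ell)$, and we conclude by compactness.
\end{proof}

The following expansion is classical.

\begin{lm}[Spherical means]
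\label{lm:kappa}
For $0\le r<t$ we have $\kappa(r,t)=t^{-N-\sigma}F(r^2/t^2)$, where $F(z)=\sum_{j\ge0}c_jz^j$ and $c_j>0$ for every $j$. Moreover, $F(z)\ge c\,(1-z)^{-1-\sigma}$ for $0\le z<1$.
\end{lm}
\begin{proof}
By homogeneity we may take $t=1$. The mean of $h(x)=|x|^{-N-\sigma}$ over a sphere of small radius $r$, centered at a unit vector $e$, is given by Pizzetti's formula:
\[
\sum_{j=0}^\infty\frac{\Delta^jh(e)}{2^j\,j!\,N\,(N+2)\cdots(N+2j-2)}\,r^{2j}.
\]
Since $\Delta|x|^{-b}=b\,(b+2-N)\,|x|^{-b-2}$, the coefficients satisfy $c_0=1$ and
\[
\frac{c_{j+1}}{c_j}=\frac{(N+\sigma+2j)\,(\sigma+2+2j)}{(N+2j)\,(2+2j)}=1+\frac\sigma j+O\left(\frac1{j^2}\right).
\]
Thus $c_j>0$ and $c_j\asymp(j+1)^\sigma$. The series converges for $r<1$, and it equals $\kappa(r,1)$ there by analyticity. The lower bound follows by comparison with the binomial series of $(1-z)^{-1-\sigma}$.
\end{proof}

\end{document}
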